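\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bone}{\beta_1^{(2)}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Sofic Entropy and Cocycle Superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a nonamenable sofic group has vanishing first $\ell^2$-Betti number if and only if every measurable real-valued cocycle over its Bernoulli shifts is cohomologous to a homomorphism. No integrability is assumed. For sofic groups, this settles the real-valued case of the conjectured characterization of the groups which satisfy Popa's cocycle superrigidity theorem. Under the same hypothesis we untwist cocycles into all countable residually torsion-free nilpotent groups. If the rank gradient vanishes, as it does for hyperbolic $3$-manifold groups, we untwist cocycles into all countable residually finite groups. The proof counts cohomology classes of microstates, by an adaptation of Hayes's volume argument for unbounded generators.
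\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the measurable cohomology of Bernoulli shifts, and what entropy has to say about it. Let a countable group $\Gamma$ act on a standard probability space $(X,\mu)$, preserving the measure, and let $G$ be a Polish group. A \emph{cocycle} is a measurable map $c\colon\Gamma\times X\to G$ with
\[c(gh,x)=c(g,hx)c(h,x)\]
almost everywhere. Two cocycles $c,c'$ are \emph{cohomologous} if $c(g,x)=u(gx)c'(g,x)u(x)^{-1}$ for some measurable $u\colon X\to G$. We say that $c$ \emph{untwists} if it is cohomologous to a homomorphism $\Gamma\to G$. Cocycles describe the time changes, the skew products and the orbit equivalences of an action, so it is a strong form of rigidity for all of them to untwist.

The \emph{Bernoulli shift} with base $(\Omega,\nu)$ is the action on $(\Omega^\Gamma,\nu^\Gamma)$ given by $(gx)(h)=x(g^{-1}h)$. Following earlier work with Sasyk on the circle group \cite{PSa}, Popa discovered that for many groups $\Gamma$ every cocycle over a Bernoulli shift untwists. His theorem allows any target in the class $\mathcal U_{\mathrm{fin}}$, which contains $\RR$, the compact metrizable groups and the countable groups. It applies when $\Gamma$ has an infinite normal subgroup with relative property (T) \cite{Popa1}, and when $\Gamma$ is the product of a nonamenable group and an infinite group \cite{Popa2}. Peterson and Sinclair \cite{PS} extended it to groups whose von Neumann algebra is $L^2$-rigid, and Tucker-Drob \cite{TD} to nonamenable inner amenable groups. Bowen and Tucker-Drob \cite{BTD} proved that the class of groups for which it holds is invariant under measure equivalence.

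Popa asked what this class is. Peterson and Sinclair showed that its members have vanishing first $\ell^2$-Betti number $\bone(\Gamma)$. The conjectured answer is that, among nonamenable groups, this is the only obstruction (see \cite{PS,Ioana,BTD}). The conjecture is easy for \emph{square-integrable} real cocycles. These are cocycles into the Koopman representation, which on the mean-zero functions embeds in a multiple of the regular representation. The difficulty is to pass from $L^2$ to arbitrary measurable functions. To our knowledge, no target group was known for which $\bone(\Gamma)=0$ by itself untwists all measurable cocycles, even among linear groups $\Gamma$. We prove that $\RR$ is such a target for every sofic group.

\begin{theorem}\label{T:real}
Let $\Gamma$ be a countable nonamenable sofic group. The following are equivalent:
\begin{enumerate}[(i)]
\item $\bone(\Gamma)=0$;
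\item every measurable real-valued cocycle over every factor of a Bernoulli shift of $\Gamma$ untwists;
\item every measurable real-valued cocycle over the Bernoulli shift with nonatomic base untwists.
\end{enumerate}
\end{theorem}

The new implication is from (i) to (ii). That (iii) implies (i) is essentially in \cite{PS}. Amenable groups have to be excluded, since their free ergodic actions carry many cocycles which do not untwist. No finite generation or finite presentation is required. The theorem applies, for instance, to all lattices in $SO(n,1)$ with $n\geq3$ and in $SU(n,1)$ with $n\geq2$. The inclusion of factors in (ii) reflects a feature of the target $\RR$. For circle-valued cocycles the corresponding statement fails even when $\Gamma$ has property (T) \cite{Popa0}.

From the real case we obtain many nonabelian targets.

\begin{theorem}\label{T:nilpotent}
Let $\Gamma$ be a countable nonamenable sofic group with $\bone(\Gamma)=0$, and let $G$ be a countable residually torsion-free nilpotent group. Then every cocycle from a Bernoulli shift of $\Gamma$ into $G$ untwists.
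\end{theorem}

This covers countable torsion-free abelian groups, free groups and right-angled Artin groups. To reach targets with torsion we strengthen the hypothesis. Write $\operatorname{rk}(\Lambda)$ for the least number of generators of $\Lambda$. We say that a finitely generated group $\Gamma$ has \emph{rank gradient zero} if
\[\inf\Big\{\frac{\operatorname{rk}(\Lambda)}{[\Gamma:\Lambda]}:\Lambda\leq\Gamma\text{ of finite index}\Big\}=0.\]
This condition implies $\bone(\Gamma)=0$.

\begin{theorem}\label{T:rf}
Let $\Gamma$ be a finitely generated nonamenable sofic group of rank gradient zero, and let $G$ be a countable residually finite group. Then every cocycle from a Bernoulli shift of $\Gamma$ into $G$ untwists.
\end{theorem}

The rank gradient is zero whenever a finite index subgroup maps onto $\ZZ$ with finitely generated kernel. By a theorem of Kielak \cite{Kielak}, this is automatic for infinite finitely generated virtually RFRS groups with $\bone=0$. The virtually RFRS groups include all virtually special groups, and in particular the fundamental groups of closed hyperbolic $3$-manifolds \cite{Agol}.

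\begin{cor}\label{C:OE}
Let $\Gamma$ be a finitely generated nonamenable virtually RFRS group with $\bone(\Gamma)=0$, for example the fundamental group of a closed hyperbolic $3$-manifold.
\begin{enumerate}[(i)]
\item Every cocycle from a Bernoulli shift of $\Gamma$ into $\RR$, or into a countable residually finite group, untwists.
\item Suppose that $\Gamma$ has no nontrivial finite normal subgroup. If a nontrivial Bernoulli shift of $\Gamma$ is orbit equivalent to a free action of a residually finite group, then the groups are isomorphic and the actions are conjugate.
\end{enumerate}
\end{cor}

We do not prove the conjecture in full. Soficity is used throughout, and we do not treat the circle or arbitrary countable targets. The method breaks down at a definite place. Real cocycles on a finite model form a vector space, so a bound on dimension controls their number. Circle-valued cocycles also see torsion in homology, which $\bone$ does not control.

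Our approach comes from Hayes's paper \cite{Hayes} on sofic entropy, an invariant introduced by Bowen \cite{Bowen}. Hayes proved that an action generated by a subrepresentation singular to the regular representation has entropy at most zero. His generators are unbounded, and replacing them by bounded ones would destroy the linear relations they satisfy. He therefore keeps them as they are, in a noncompact model, and uses tightness only when the time comes to count. The linear relations force the microstates to lie close to a subspace of small dimension, and a volume estimate shows that there are few of them. A measurable real cocycle is an unbounded family of functions tied together by linear relations, and $\bone(\Gamma)=0$ says that these relations leave almost no dimension beyond the coboundaries. So the same strategy suggests itself.

Two things have to be added. First, the generators in \cite{Hayes} lie in $L^2$, so errors can be estimated in norm, whereas our cocycles have no moments at all. On a finite model the cocycle identity fails on a sparse set, by amounts over which we have no control. We delete the offending equations. Recording \emph{where} they are costs little entropy, and deleting them adds little to the dimension, however badly they fail. This shows that the microstates meet only subexponentially many approximate cohomology classes (Theorem \ref{T:countreal}). Second, a count on finite models has to be turned into a statement about the action. Here we use the volume argument again, in the way that Hayes obtains spectral gap from entropy \cite{Hayes,Hayes2}. A transfer function between two nearby microstates is almost invariant. By nonamenability it lies near a subspace of small dimension, so it carries no information. The result is an estimate which is uniform over the group (Theorem \ref{T:uniform}), and Popa's arguments finish the proof.

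Several earlier works connect entropy with cohomology. Gaboriau and Seward \cite{GS} bound the entropy of spaces of cocycles over finite fields in terms of cost and $\ell^2$-Betti numbers. Our count for finite targets is close in spirit to their upper bound. Austin \cite{Austin} uses cohomology classes of microstates to show that certain model spaces are disconnected. Shlyakhtenko \cite{Shl} uses $\bone=0$ to bound covering numbers of matrix microstates. Our use of large deviations is a quantitative form of Kerr's theorem \cite{Kerr} that Bernoulli shifts have completely positive entropy. We work directly with microstates, and no result of entropy theory is needed.

\section{Preliminaries}

\subsection{Notational Conventions}

Throughout, $\Gamma$ is a countable nonamenable group with left regular representation $\lambda$. By Kesten's criterion we may fix a finite set $S\subseteq\Gamma$ and $r\in(0,1)$ with
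\begin{equation}\label{E:kesten}
\Big\|\frac1{2|S|}\sum_{s\in S}\big(\lambda(s)+\lambda(s)^*\big)\Big\|\leq r.
\end{equation}
We write $(X,\mu)=(\Omega^\Gamma,\nu^\Gamma)$ for a Bernoulli shift. Its Koopman representation on the mean-zero functions embeds in a multiple of $\lambda$. Applying \eqref{E:kesten} to $1_Z-\mu(Z)$ gives, for every Borel set $Z$,
\begin{equation}\label{E:gap}
\mu(Z)(1-\mu(Z))\leq\frac1{2(1-r)}\max_{s\in S}\mu(sZ\triangle Z).
\end{equation}
A \emph{Bernoulli factor} is a factor of a Bernoulli shift. Finite products of Bernoulli factors are Bernoulli factors, and so are ergodic. A Borel function on $X$ is \emph{local} if it depends on finitely many coordinates. Every measurable function from $X$ to a separable metric space is a limit in measure of local functions.

For $t\in[0,1]$, let $\nu_t$ be the law of a pair of points of $\Omega$ which are equal with law $\nu$ with probability $1-t$, and are independent with law $\nu$ otherwise. Put $\mu_t=\nu_t^\Gamma$. Then $(X\times X,\mu_t)$ is again a Bernoulli shift, and $\mu_1=\mu\otimes\mu$. Let $P_t$ be the associated Markov operator on $L^2(X)$. It is a tensor product of copies of $(1-t)\mathrm{Id}+t\int\cdot\,d\nu$. Hence it depends strongly continuously on $t$, and it lies between the projection onto the constants and the identity. The same holds on $L^2(\Omega^d)$. For a square-integrable Hilbert space valued function $f$ on $X$ we set
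\[\cE_t(f)=\int\|f(x)-f(y)\|^2\,d\mu_t(x,y)=2\big(\|f\|_2^2-\ip{P_tf,f}\big).\]

We give $M_k(\CC)$ the Hilbert--Schmidt norm, normalized so that unitaries have norm one. We write $[d]=\{1,\dots,d\}$. For a function $z$ on a subset of $E\times[d]$, with $E$ finite, $\|z\|_2^2$ is $1/d$ times the sum of the squared norms of its values. The same notation is used for functions on $[d]$.

We use two standard counting estimates. A ball of radius $M$ in an $n$-dimensional real normed space is covered by at most $(1+2M/\eps)^n$ balls of radius $\eps$. For $\alpha\leq1/2$, an $n$-element set has at most $e^{nH(\alpha)}$ subsets of size at most $\alpha n$, where $H(\alpha)=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)$.

\subsection{Preliminaries on Sofic Groups and $\ell^2$-Betti Numbers}

\begin{definition}
A \emph{sofic approximation} of $\Gamma$ is a sequence of maps $\sigma_i\colon\Gamma\to S_{d_i}$ with the following two properties. For all $g,h$, the proportion of $v\in[d_i]$ with $\sigma_i(g)\sigma_i(h)v=\sigma_i(gh)v$ tends to $1$. For all $g\neq h$, the proportion with $\sigma_i(g)v=\sigma_i(h)v$ tends to $0$. The group is \emph{sofic} if it has a sofic approximation.
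\end{definition}

We drop the index $i$ and write $\sigma,d$. The notation $o(d)$ refers to the limit $i\to\infty$. For $a\in\Omega^d$ and $v\in[d]$, define $a_v\in X$ by
\[a_v(h)=a(\sigma(h)^{-1}v).\]
For a local function $f$, put $f^a(v)=f(a_v)$. Fix a finite set $F\subseteq\Gamma$ and $g\in\Gamma$. For all but $o(d)$ points $v$, the map $h\mapsto\sigma(h)^{-1}v$ is injective on $F$, and $a_{\sigma(g)v}$ agrees with $ga_v$ on $F$ for every $a$.

\begin{lemma}\label{L:LD}
Let $a(1),\dots,a(d)$ be independent random variables. For $v\in[d]$, let $\phi_v$ be a $[0,4]$-valued function of the variables $a(\sigma(h)^{-1}v)$, $h\in F$. Then for $\gamma>0$,
\[\mathbb P\Big(\Big|\frac1d\sum_v(\phi_v-\mathbb E\phi_v)\Big|\geq\gamma\Big)\leq2\exp\Big(-\frac{\gamma^2d}{8|F|^2}\Big).\]
In particular, if $\phi$ is a bounded local function and $a$ has law $\nu^d$, then $\frac1d\sum_v\phi(a_v)\to\int\phi\,d\mu$ in probability.
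\end{lemma}

\begin{proof}
Changing one variable changes the average by at most $4|F|/d$. Apply the bounded differences inequality \cite{McD}.
\end{proof}

Note that the exponent does not depend on the sofic approximation. The next observation is due to L\"uck \cite{Luck94}.

\begin{lemma}\label{L:integer}
Let $Y$ be an integer matrix with $n$ columns and operator norm at most $L$, where $L\geq1$. For $0<\tau<1$, the matrix $Y^*Y$ has at most $2n\log L/\log(1/\tau)$ eigenvalues in $(0,\tau]$.
\end{lemma}

\begin{proof}
The product of the nonzero eigenvalues is, up to sign, a coefficient of the characteristic polynomial. It is therefore at least $1$. If $m$ eigenvalues lie in $(0,\tau]$, the product is at most $\tau^mL^{2n}$.
\end{proof}

Together with convergence of moments, this gives the sofic form of L\"uck's approximation theorem \cite{ES}: if $Y$ is a matrix over $\ZZ\Gamma$ and $\sigma(Y)$ is obtained by replacing group elements by permutation matrices, then $\frac1d\rank\sigma(Y)$ converges to the von Neumann rank of $Y$.

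For a finite set $E\subseteq\Gamma$, let $T(E)=\{(g,h):g,h,gh\in E\}$. Define $D\colon\RR^{d}\to\RR^{E\times[d]}$ and $\partial\colon\RR^{E\times[d]}\to\RR^{T(E)\times[d]}$ by
\begin{align*}
(Du)(g,v)&=u(\sigma(g)v)-u(v),\\
(\partial z)(g,h,v)&=z(g,\sigma(h)v)+z(h,v)-z(gh,v).
\end{align*}
Then $\partial Du$ vanishes at $(g,h,v)$ whenever $\sigma(g)\sigma(h)v=\sigma(gh)v$. The following lemma is the only place where the hypothesis $\bone(\Gamma)=0$ is used in the proof of untwisting.

\begin{lemma}\label{L:betti}
Suppose that $\bone(\Gamma)=0$. Let $E_0\subseteq\Gamma$ be finite and let $\eta>0$. There is a finite set $E_1\supseteq E_0\cup\{e\}$ such that, along any sofic approximation and for all large $i$,
\[\dim\res(\ker\partial)\leq(1+\eta)d.\]
Here $\partial$ is formed using $E_1$, and $\res\colon\RR^{E_1\times[d]}\to\RR^{E_0\times[d]}$ is the restriction map.
\end{lemma}

\begin{proof}
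We use L\"uck's dimension function for modules over the group von Neumann algebra $L(\Gamma)$. It is additive on short exact sequences and continuous along directed unions \cite[Theorem 6.7]{Luck}. Let $C_1$ and $C_2$ be the free left $L(\Gamma)$-modules on symbols $[g]$ and $[g,h]$. Define $d_1\colon C_1\to L(\Gamma)$ and $d_2\colon C_2\to C_1$ by
\[d_1[g]=g^{-1}-1,\qquad d_2[g,h]=h^{-1}[g]+[h]-[gh].\]
Up to relabeling the bases, this is the bar complex, so $\dim(\ker d_1/\im d_2)=\bone(\Gamma)=0$. As $\dim\im d_1\leq1$, we get $\dim(C_1/\im d_2)\leq1$.

Let $M$ be the span of the $[g]$ with $g\in E_0$. Then $\dim(M\cap\im d_2)\geq|E_0|-1$. The module $\im d_2$ is the directed union of the modules $N_E$ spanned by the $d_2[g,h]$ with $(g,h)\in T(E)$. So for some finite $E_1\supseteq E_0\cup\{e\}$,
\[\dim(M+N_{E_1})-\dim N_{E_1}=|E_0|-\dim(M\cap N_{E_1})\leq1+\eta/2.\]
The two dimensions on the left are von Neumann ranks of matrices over $\ZZ\Gamma$. Up to perturbations of rank $o(d)$, the images of these matrices under $\sigma$ are $\binom{\partial}{\res}$ and $\partial$. Since
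\[\dim\res(\ker\partial)=\rank\binom{\partial}{\res}-\rank\partial,\]
the approximation theorem completes the proof.
\end{proof}

\section{Entropy of a Cocycle Modulo Coboundaries}

A cocycle over $X$ turns a random $a\in\Omega^d$ into an approximate cocycle on $[d]$. Sofic entropy would count these up to a small error. We count them up to a small error and a change of gauge. We only need to know when the growth rate vanishes, and we are free to choose the sofic approximation.

\begin{definition}\label{D:zero}
A cocycle $c\colon\Gamma\times X\to U(k)$ has \emph{zero entropy modulo coboundaries} if the following holds. Suppose we are given a finite set $E\subseteq\Gamma$, numbers $\eps,\kappa>0$, and local functions $f_g\colon X\to U(k)$ with
\[\|f_g-c(g,\cdot)\|_2<\eps\qquad(g\in E).\]
Then there is a sofic approximation such that, for all large $i$, there is a family of at most $e^{\kappa d}$ disjoint Borel subsets of $\Omega^d$, called \emph{cells}, with the following properties. The cells have total $\nu^d$-measure at least $1/2$. Whenever $a$ and $b$ lie in the same cell, there is a function $u\colon[d]\to U(k)$ with
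\begin{equation}\label{E:gauge}
\big\|f_g^a-(u\circ\sigma(g))\,f_g^b\,u^{-1}\big\|_2<3\eps\qquad(g\in E).
\end{equation}
\end{definition}

We now come to the main counting argument. The order in which the constants are chosen matters. In particular, the bound $M$ is chosen before the set $E_1$, and no bound is ever placed on the values of the cocycle on $E_1\setminus E_0$.

\begin{theorem}\label{T:countreal}
Let $\Gamma$ be sofic with $\bone(\Gamma)=0$, and let $c\colon\Gamma\times X\to\RR$ be a measurable cocycle. Then $e^{ic}$ has zero entropy modulo coboundaries.
\end{theorem}

\begin{proof}
Let $E,\eps,\kappa,(f_g)$ be as in Definition \ref{D:zero}, and take any sofic approximation. Put $E_0=E\cup S$ and $n=|E_0|$. By \eqref{E:kesten}, $E_0$ generates an infinite group.

\emph{Step 1: We choose the constants.} Choose $\alpha\in(0,1/2)$ with
\[nH(\alpha)<\kappa/4,\qquad 4\alpha n<\eps^2/2.\]
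By tightness, choose $M>1$ with $\mu(|c(g,\cdot)|>M-1)<\alpha$ for all $g\in E_0$. Next choose $\eta>0$ with
\[4\eta\log\big(1+16M\sqrt n/\eps\big)<\kappa/2.\]
Let $E_1$ be given by Lemma \ref{L:betti}, and put $T=T(E_1)$. The norm of $\partial$ is at most $3|T|$. Choose $\tau\in(0,1)$ with $2|E_1|\log(3|T|)/\log(1/\tau)<\eta$. Then choose $\zeta\in(0,1/2)$ with
\[|T|\zeta<\eta,\qquad|T|H(\zeta)<\kappa/4,\qquad\zeta\sqrt{|T|/\tau}<\eps/8.\]
Finally, choose real local functions $c_g$, $g\in E_1$, so close in measure to $c(g,\cdot)$ that
\begin{align*}
&\|e^{ic_g}-f_g\|_2<\eps&&(g\in E),\\
&\mu(|c_g|>M)<\alpha&&(g\in E_0),\\
&\mu\big(\{x:|c_g(hx)+c_h(x)-c_{gh}(x)|>\zeta\}\big)<\zeta&&((g,h)\in T).
\end{align*}

\emph{Step 2: We record the exceptional sets.} For $a\in\Omega^d$, define $z^a\in\RR^{E_1\times[d]}$ by $z^a(g,v)=c_g(a_v)$. Put
\begin{align*}
A_a&=\{(g,v)\in E_0\times[d]:|z^a(g,v)|>M\},\\
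B_a&=\{(g,h,v)\in T\times[d]:|\partial z^a(g,h,v)|>\zeta\text{ or }\sigma(g)\sigma(h)v\neq\sigma(gh)v\}.
\end{align*}
Call $a$ \emph{good} if $|A_a|\leq\alpha nd$, $|B_a|\leq\zeta|T|d$, and $\|e^{iz^a(g,\cdot)}-f_g^a\|_2<\eps$ for all $g\in E$. By Lemma \ref{L:LD}, the measure of the set of good $a$ tends to $1$. As $a$ ranges over the good points, the pair $(A_a,B_a)$ takes at most $e^{\kappa d/2}$ values. Fix one such value $(A,B)$.

\emph{Step 3: We find a subspace of small dimension.} Let $\partial_B$ be the matrix $\partial$ with the rows in $B$ deleted. Let $N$ be the span of the eigenvectors of $\partial_B^*\partial_B$ with eigenvalue at most $\tau$. Then
\[\ker\partial\subseteq\ker\partial_B\subseteq N.\]
The first inclusion has codimension at most $|B|\leq\eta d$. The second has codimension at most $\eta d$, by Lemma \ref{L:integer}. So Lemma \ref{L:betti} gives $\dim\res(N)\leq(1+3\eta)d$ for large $i$.

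By the definition of $B$ we have $\im D\subseteq\ker\partial_B\subseteq N$. The kernel of $\res\circ D$ consists of the functions which are constant on the orbits of the group generated by $\sigma(E_0)$. There are $o(d)$ such orbits, because $E_0$ generates an infinite group. Thus, for large $i$, the subspace $\res(\im D)$ has codimension at most $4\eta d$ in $\res(N)$.

Let $R$ be the restriction map from $\RR^{E_1\times[d]}$ to the coordinates in $(E_0\times[d])\setminus A$. It factors through $\res$. Therefore
\[W=R(N)\ominus R(\im D)\]
has dimension at most $4\eta d$.

\emph{Step 4: We count.} Let $a$ be good with $(A_a,B_a)=(A,B)$. Then $\|\partial_Bz^a\|_2\leq\zeta\sqrt{|T|}$, so the distance from $z^a$ to $N$ is at most $\zeta\sqrt{|T|/\tau}<\eps/8$. Let $w_a$ be the orthogonal projection of $Rz^a$ onto $W$. It follows that for some $u_a\in\RR^d$,
\[\|Rz^a-RDu_a-w_a\|_2<\eps/8.\]
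By the definition of $A$, we also have $\|w_a\|_2\leq\|Rz^a\|_2\leq M\sqrt n$. The ball of radius $M\sqrt n$ in $W$ can be partitioned into at most
\[\big(1+16M\sqrt n/\eps\big)^{4\eta d}\leq e^{\kappa d/2}\]
Borel sets of diameter at most $\eps/4$. Sort the good points $a$ according to the pair $(A_a,B_a)$ and the piece containing $w_a$. This produces at most $e^{\kappa d}$ cells.

Suppose that $a,b$ lie in the same cell, and put $u=u_a-u_b$. Then $\|R(z^a-z^b-Du)\|_2\leq\eps/2$. For $g\in E$ we obtain
\[\big\|e^{iz^a(g,\cdot)}-e^{iu\circ\sigma(g)}e^{iz^b(g,\cdot)}e^{-iu}\big\|_2^2\leq\frac{\eps^2}4+\frac{4|A|}d<\eps^2.\]
Since $a$ and $b$ are good, \eqref{E:gauge} holds for the function $e^{iu}$.
\end{proof}

For a finite target no linear structure is available. Instead we use that a cocycle is determined up to cohomology by its values on a generating set of a finite index subgroup.

\begin{theorem}\label{T:countfinite}
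Let $\Gamma$ be finitely generated and sofic, of rank gradient zero. Let $G$ be a finite subgroup of $U(k)$. Then every cocycle $c\colon\Gamma\times X\to G$ has zero entropy modulo coboundaries.
\end{theorem}

\begin{proof}
Let $E,\eps,\kappa,(f_g)$ be given. Choose a finite index subgroup $\Lambda$ with a symmetric generating set $Y$ such that $|Y|\log|G|\leq\kappa[\Gamma:\Lambda]$. Let $Q$ be a set of representatives for $\Gamma/\Lambda$. Take the product $\sigma$ of any sofic approximation with the action on $\Gamma/\Lambda$, and let $V\subseteq[d]$ be the set of points whose second coordinate is the coset $\Lambda$. Then $V$ is invariant under $\sigma(Y)$, and $(q,v)\mapsto\sigma(q)v$ is a bijection $Q\times V\to[d]$.

For each $g\in E$ and $q\in Q$, fix an expression $gq=q'y_1\cdots y_m$ with $q'\in Q$ and $y_j\in Y$. The cocycle identity gives
\begin{equation}\label{E:rewrite}
c(g,qx)=c(q',y_1\cdots y_mx)\,c(y_1,y_2\cdots y_mx)\cdots c(y_m,x)\,c(q,x)^{-1}.
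\end{equation}
Fix $\zeta>0$ with $8|Q|\zeta<\eps^2$. Choose $G$-valued local functions $c_h$, for $h\in E\cup Y\cup Q$, very close in measure to $c(h,\cdot)$. We require that $\|c_g-f_g\|_2<\eps$ for $g\in E$, and that each identity \eqref{E:rewrite} holds for the $c_h$ outside a set of measure less than $\zeta$.

Put $z^a(h,v)=c_h(a_v)$. Given $(g,q)$ and $v$, write $v_j=\sigma(y_{j+1})\cdots\sigma(y_m)v$ for $0\leq j\leq m$. Call $a$ good if $\|z^a(g,\cdot)-f_g^a\|_2<\eps$ for all $g\in E$, and if for each $(g,q)$ all but at most $\zeta d$ points $v\in[d]$ satisfy
\begin{equation}\label{E:rewrite2}
\begin{aligned}
\sigma(g)\sigma(q)v&=\sigma(q')v_0,\\
z^a(g,\sigma(q)v)&=z^a(q',v_0)\,z^a(y_1,v_1)\cdots z^a(y_m,v_m)\,z^a(q,v)^{-1}.
\end{aligned}
\end{equation}
By Lemma \ref{L:LD}, the measure of the set of good $a$ tends to $1$. Sort the good points according to the restriction of $z^a$ to $Y\times V$. This gives at most $|G|^{|Y|d/[\Gamma:\Lambda]}\leq e^{\kappa d}$ cells.

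For $a,b$ in the same cell, define
\[u(\sigma(q)v)=z^a(q,v)z^b(q,v)^{-1}\qquad(q\in Q,\ v\in V).\]
Suppose that $v\in V$ and that \eqref{E:rewrite2} holds for both $a$ and $b$. The factors indexed by the $y_j$ are the same for $a$ and for $b$. So at $w=\sigma(q)v$ we have $z^a(g,w)=u(\sigma(g)w)z^b(g,w)u(w)^{-1}$. For each $g$ this fails for at most $2|Q|\zeta d$ points $w$, which contribute at most $8|Q|\zeta<\eps^2$ to the squared norm. This proves \eqref{E:gauge}.
\end{proof}

\section{Rigidity Consequences of Zero Entropy}

\subsection{Cohomological Preliminaries}

We begin with criteria for untwisting. Parts (i), (ii) and (iv) of the next lemma are versions of Popa's arguments \cite{Popa1} (see also \cite{Furman}), and part (iii) rests on a theorem of Moore and Schmidt \cite{MS}. We include the short proofs so that the forms we need are available.

\begin{lemma}\label{L:criteria}
Let $G$ be either $\RR$ or a countable group, and let $Y,Z$ be Bernoulli factors.
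\begin{enumerate}[(i)]
\item Let $c_1,c_2$ be $G$-valued cocycles over $Z$. If $W\colon Z\times Y\to G$ satisfies $W(gz,gy)=c_1(g,z)W(z,y)c_2(g,z)^{-1}$, then $W$ is almost everywhere a function of $z$.
\item Let $c$ be a $G$-valued cocycle over $Y$. If $c(g,x)$ and $c(g,y)$ are cohomologous as cocycles over $Y\times Y$, then $c$ untwists.
\item Let $c$ be a real cocycle over $Y$. If the family of random variables $c(g,x)-c(g,y)$, $g\in\Gamma$, on $Y\times Y$ is tight, then $c$ untwists.
\item Let $G$ be countable and let $c$ be a $G$-valued cocycle over the Bernoulli shift $X$. Suppose that for some integer $m\geq1$,
\[\mu_{1/m}\big(c(g,x)\neq c(g,y)\big)\leq1/10\quad\text{for all }g\in\Gamma.\]
Then $c$ untwists.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Delta$ be the usual metric on $\RR$, or the discrete metric. It is bi-invariant, so $\Delta(W(z,y),W(z,y'))$ is an invariant function on $Z\times Y\times Y$, and hence is constant. Two independent samples from a measure on a separable metric space are arbitrarily close with positive probability. So the constant is $0$.

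(ii) Let $w(gx,gy)=c(g,x)w(x,y)c(g,y)^{-1}$. By (i), the function $w(x,y)^{-1}w(x,z)$ does not depend on $x$. Fixing a typical $y$, we get $w(x,z)=u(x)u'(z)$ for some measurable $u,u'$. Then
\[u(gx)^{-1}c(g,x)u(x)=u'(gz)c(g,z)u'(z)^{-1}.\]
Both sides are therefore constant for each $g$, and a constant cocycle is a homomorphism.

(iii) Write $p=(x,y)$ and $b(g,p)=c(g,x)-c(g,y)$. The action $g(p,s)=(gp,s+b(g,p))$ on $Y^2\times\RR$ preserves the product measure. Choose $L>0$ so that $|b(g,\cdot)|\leq L$ with probability at least $1/2$ for every $g$. Let $\xi_0$ be the indicator of $Y^2\times[-L,L]$. Then $\ip{g\xi_0,\xi_0}\geq L/2$ for all $g$. So the element $\xi$ of least norm in the closed convex hull of the orbit of $\xi_0$ is invariant and nonzero. By ergodicity, $\xi(p,\cdot)\neq0$ for almost every $p$. Let $w(p)$ be the least median of the finite measure $\xi(p,s)^2\,ds$. Then $w(gp)=w(p)+b(g,p)$, and (ii) applies.

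(iv) Define a unitary representation on $L^2(X\times X,\mu_{1/m};\ell^2(G))$ by
\[(g\xi)(gx,gy)(k)=\xi(x,y)\big(c(g,x)^{-1}kc(g,y)\big).\]
The constant function $\xi_0=\delta_e$ satisfies $\|g\xi_0-\xi_0\|_2^2\leq1/5$ for all $g$. As in (iii), there is an invariant $\xi$ with $\|\xi-\xi_0\|_2^2\leq1/5$. Consider the set of $(x,y)$ for which exactly one $k$ has $|\xi(x,y)(k)|>1/2$. It is invariant, and it has positive measure because it contains the set where $\|\xi(x,y)-\delta_e\|^2<1/4$. So it is conull. Calling this element $w(x,y)$, we have
\[w(gx,gy)=c(g,x)w(x,y)c(g,y)^{-1}\qquad\mu_{1/m}\text{-almost everywhere}.\]

Now take $(x,y,U)$ in the Bernoulli shift $X\times X\times[0,1]^\Gamma$. For $0\leq j\leq m$, let $x^{j}(h)$ be $y(h)$ if $U(h)\leq j/m$, and $x(h)$ otherwise. Almost surely $x^0=x$ and $x^m=y$, and each pair $(x^{j-1},x^j)$ has law $\mu_{1/m}$. The product $w(x^0,x^1)\cdots w(x^{m-1},x^m)$ implements a cohomology between $c(g,x)$ and $c(g,y)$. By (i) it does not depend on $U$, so (ii) applies.
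\end{proof}

The spectral gap \eqref{E:gap} lets us move from one target to another.

\begin{lemma}\label{L:permanence}
Let $G$ be countable and let $c\colon\Gamma\times X\to G$ be a cocycle. Then $c$ untwists in each of the following cases.
\begin{enumerate}[(i)]
\item $G$ is a subgroup of $\RR$, not necessarily closed, and $c$ untwists as a real cocycle.
\item There are normal subgroups $N_1\supseteq N_2\supseteq\cdots$ of $G$ with trivial intersection such that $c$ untwists modulo each $N_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $G$ is countable and $P_t$ is strongly continuous, $\mu_t(c(s,x)\neq c(s,y))\to0$ as $t\to0$. Choose $m$ so that this quantity is at most $(1-r)/50$ for all $s\in S$ and $t\leq1/m$. Suppose that a Borel set $Z\subseteq X\times X$ has the following property for $s\in S$, up to $\mu_t$-null sets:
\begin{equation}\label{E:almostinv}
\text{if }c(s,x)=c(s,y),\text{ then }(x,y)\in Z\iff(sx,sy)\in Z.
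\end{equation}
Applying \eqref{E:gap} to the Bernoulli shift $\mu_t$ gives $\mu_t(Z)(1-\mu_t(Z))\leq1/100$ for $t\leq1/m$. Thus $\mu_t(Z)\leq1/50$ or $\mu_t(Z)\geq49/50$.

(i) Write $c(g,x)=u(gx)+\rho(g)-u(x)$ with $u$ real-valued. The set $Z=\{u(x)>u(y)\}$ satisfies \eqref{E:almostinv}, and by symmetry its measure is at most $1/2$. So $\mu_{1/m}(u(x)\neq u(y))\leq1/25$. Hence $\mu_{1/m}(c(g,x)\neq c(g,y))\leq2/25$ for every $g$, and Lemma \ref{L:criteria}(iv) applies.

(ii) Write $c(g,x)N_j=u_j(gx)\rho_j(g)u_j(x)^{-1}$ in $G/N_j$. The set $Z_j=\{u_j(x)=u_j(y)\}$ satisfies \eqref{E:almostinv}. Its measure $\mu_t(Z_j)$ is continuous in $t$ and equals $1$ at $t=0$. Therefore $\mu_{1/m}(Z_j)\geq49/50$, and
\[\mu_{1/m}\big(c(g,x)N_j\neq c(g,y)N_j\big)\leq1/25\]
for all $g$ and $j$. Let $j\to\infty$ and apply Lemma \ref{L:criteria}(iv).
\end{proof}

\subsection{A Uniform Estimate}

The next theorem converts the counts of the previous section into a statement about the action itself. Recall that $S$ and $r$ were fixed in \eqref{E:kesten} and depend only on $\Gamma$.

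\begin{theorem}\label{T:uniform}
Suppose that $c\colon\Gamma\times X\to U(k)$ has zero entropy modulo coboundaries. Then for all $g\in\Gamma$ and $t\in[0,1]$,
\[\cE_t(c(g,\cdot))\leq\frac{32}{1-r}\max_{s\in S}\cE_t(c(s,\cdot)).\]
\end{theorem}

\begin{proof}
Fix $g$, $t$ and $\eps\in(0,1)$, and put $\delta=\max_{s\in S}\cE_t(c(s,\cdot))^{1/2}$. For $h\in E=S\cup\{g\}$, choose local functions $f_h\colon X\to U(k)$ with $\|f_h-c(h,\cdot)\|_2<\eps$. Let $F$ be a nonempty finite set of coordinates on which they depend. Put
\[\kappa=\frac{(\eps^2/2)^2}{16|F|^2}.\]
In Lemma \ref{L:LD}, a deviation of $\eps^2/2$ then has probability at most $2e^{-2\kappa d}$. Take the sofic approximation and the cells provided by Definition \ref{D:zero} for these data. All statements below are for large $i$.

\emph{Step 1: We fix one microstate.} Let $(a,b)$ have law $\nu_t^d$. Since $P_t$ dominates the projection onto the constants, the probability that $a$ and $b$ lie in a common cell is
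\[\sum_C\ip{P_t1_C,1_C}\geq\sum_C\nu^d(C)^2\geq\tfrac14e^{-\kappa d}.\]
Let $\phi(y)=1-\|P_tf_g(y)\|^2$. This is a $[0,1]$-valued function of the coordinates in $F$. As $0\leq P_t\leq1$,
\[\int\phi\,d\mu=1-\|P_tf_g\|_2^2\geq1-\ip{P_tf_g,f_g}=\tfrac12\cE_t(f_g).\]
Also $\cE_t(f_s)^{1/2}\leq\delta+2\eps$ for $s\in S$. By Lemma \ref{L:LD}, outside an event of probability $2(|S|+1)e^{-2\kappa d}$ we have both
\begin{align}
\|f_s^a-f_s^b\|_2&\leq\delta+3\eps\qquad(s\in S),\label{E:close}\\
\frac1d\sum_v\phi(b_v)&\geq\tfrac12\cE_t(f_g)-\eps^2.\label{E:variance}
\end{align}
By Fubini's theorem we may fix $b$ satisfying \eqref{E:variance} with the following property. The set $\mathcal A$ of those $a$ which lie in the same cell as $b$ and satisfy \eqref{E:close} has conditional probability at least $\frac18e^{-\kappa d}$, given $b$. Note that the coordinates of $a$ are conditionally independent given $b$.

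\emph{Step 2: We show that the transfer functions lie near a subspace of dimension $o(d)$.} Let $\mathcal H$ be the Hilbert space of functions $[d]\to M_k(\CC)$. For $s\in S$, define a unitary $V_s$ on $\mathcal H$ by
\[(V_s\xi)(\sigma(s)v)=f_s^b(v)\,\xi(v)\,f_s^b(v)^{-1}.\]
Put
\[K=\frac1{2|S|}\sum_{s\in S}(V_s+V_s^*),\qquad r'=\frac{1+r}2,\qquad p=\chi_{(r',1]}(K).\]
The normalized trace of a word in the $V_s^{\pm1}$ is bounded in modulus by the proportion of fixed points of the same word in the $\sigma(s)^{\pm1}$. This proportion tends to $0$ unless the word is trivial in $\Gamma$. By \eqref{E:kesten}, it follows that $\limsup_i\tr(K^{2m})\leq r^{2m}$ for every $m$. Hence $\limsup_i\tr(p)\leq(r/r')^{2m}$ for every $m$, so $p$ has rank $o(d)$.

For each $a\in\mathcal A$, choose $u_a\colon[d]\to U(k)$ satisfying \eqref{E:gauge}. For $s\in S$, we have by \eqref{E:gauge} and \eqref{E:close} that
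\[\|V_su_a-u_a\|_2=\|f_s^bu_a-(u_a\circ\sigma(s))f_s^b\|_2\leq\delta+6\eps.\]
Since $1-K\geq(1-r')(1-p)$,
\[\|u_a-pu_a\|_2^2\leq\frac{\ip{(1-K)u_a,u_a}}{1-r'}=\frac1{1-r'}\cdot\frac1{2|S|}\sum_{s\in S}\|V_su_a-u_a\|_2^2\leq J^2,\]
where $J=(\delta+6\eps)/\sqrt{1-r}$.

The unit ball of $p\mathcal H$ is covered by $e^{o(d)}$ balls of radius $\eps/2$. From each of these balls which contains some $pu_a$, select one such $a$. This gives a set $\mathcal N$ of $e^{o(d)}$ functions $[d]\to U(k)$ such that every $u_a$ is within $2J+\eps$ of a member of $\mathcal N$. Now use \eqref{E:gauge} for the element $g$. For every $a\in\mathcal A$ there is $u\in\mathcal N$ with
\[\big\|f_g^a-(u\circ\sigma(g))f_g^bu^{-1}\big\|_2\leq4J+5\eps.\]

\emph{Step 3: We compare with the large deviation bound.} By Steps 1 and 2 there is a single function $\xi\colon[d]\to U(k)$ such that
\[\mathbb P\big(\|f_g^a-\xi\|_2\leq4J+5\eps\ \big|\ b\big)\geq e^{-\kappa d-o(d)}>2e^{-2\kappa d}.\]
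Lemma \ref{L:LD}, applied to the conditional law of $a$, therefore forces
\[\mathbb E\big(\|f_g^a-\xi\|_2^2\ \big|\ b\big)\leq(4J+5\eps)^2+\eps^2/2.\]
On the other hand, suppose that $h\mapsto\sigma(h)^{-1}v$ is injective on $F$. Then $f_g(a_v)$ has conditional mean $P_tf_g(b_v)$ and conditional variance $\phi(b_v)$. So $\mathbb E(\|f_g(a_v)-\xi(v)\|^2\mid b)\geq\phi(b_v)$. This applies to all but $o(d)$ points $v$, and \eqref{E:variance} gives
\[\tfrac12\cE_t(f_g)\leq(4J+5\eps)^2+2\eps^2.\]
Letting $\eps\to0$, we obtain $\cE_t(c(g,\cdot))\leq32\delta^2/(1-r)$.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{T:real}]
Assume (i), and let $c$ be a real cocycle over a factor $Y$ of the Bernoulli shift $X$. We may regard $c$ as a cocycle over $X$. Put $b_g(x,y)=c(g,x)-c(g,y)$. For every $\theta\in\RR$, Theorem \ref{T:countreal} applies to $\theta c$. Theorem \ref{T:uniform} with $t=1$ then gives
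\[\sup_{g\in\Gamma}\int(1-\cos\theta b_g)\,d\mu_1\leq\frac{32}{1-r}\max_{s\in S}\int(1-\cos\theta b_s)\,d\mu_1.\]
The right side tends to $0$ as $\theta\to0$. Combined with the standard inequality
\[\mu_1\big(|b_g|>2/\theta_0\big)\leq\frac1{\theta_0}\int_{-\theta_0}^{\theta_0}\int(1-\cos\theta b_g)\,d\mu_1\,d\theta,\]
this shows that the family $(b_g)_{g\in\Gamma}$ is tight. The law of $b_g$ is the same on $Y\times Y$ as on $X\times X$. By Lemma \ref{L:criteria}(iii), $c$ untwists over $Y$. This proves (ii), and (ii) trivially implies (iii).

Suppose that (i) fails. Then there is an unbounded $1$-cocycle $q\colon\Gamma\to\ell^2(\Gamma,\RR)$ for the regular representation \cite{PT}. Let $X=\RR^\Gamma$ with the standard Gaussian product measure. The formula
\[c(g,x)=\sum_{h\in\Gamma}q(g^{-1})(h)\,x(h)\]
defines a real cocycle. If it untwisted, the variables $c(g,x)-c(g,y)$ would form a tight family. But they are centered Gaussians with unbounded variances $2\|q(g^{-1})\|_2^2$. So (iii) fails.
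\end{proof}

\begin{proof}[Proof of Theorem \ref{T:nilpotent}]
A countable torsion-free abelian group embeds in $\RR$ as an abstract group. For such $G$ the result follows from Theorem \ref{T:real} and Lemma \ref{L:permanence}(i).

Next let $G$ be torsion-free nilpotent, with center $A$. Then $G/A$ is torsion-free and has smaller nilpotency class. By induction we may replace $c$ by a cohomologous cocycle which is a homomorphism modulo $A$. Then
\[b(g,(x,y))=c(g,x)c(g,y)^{-1}\]
is an $A$-valued cocycle over the Bernoulli shift $X\times X$. By the abelian case we may write, in additive notation,
\[b(g,(x,y))=w(gx,gy)+\rho(g)-w(x,y).\]
Exchanging $x$ and $y$ changes the sign of $b$. So $w'(x,y)=w(x,y)+w(y,x)$ satisfies $w'(gx,gy)=w'(x,y)-2\rho(g)$. By Lemma \ref{L:criteria}(i), with $Z$ a point, $w'$ is constant. Hence $2\rho=0$, and $\rho=0$ because $A$ is torsion-free. Since $w$ takes central values, it implements a cohomology between $c(g,x)$ and $c(g,y)$. By Lemma \ref{L:criteria}(ii), $c$ untwists.

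In general, $G$ has a decreasing sequence of normal subgroups with trivial intersection and torsion-free nilpotent quotients. Apply Lemma \ref{L:permanence}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rf}]
By Lemma \ref{L:permanence}(ii) we may assume that $G$ is finite. Embed $G$ in $U(|G|)$ by its regular representation. Distinct elements are then at distance $\sqrt2$, so
\[\cE_t(c(g,\cdot))=2\mu_t\big(c(g,x)\neq c(g,y)\big).\]
By Theorems \ref{T:countfinite} and \ref{T:uniform},
\[\sup_{g\in\Gamma}\mu_t\big(c(g,x)\neq c(g,y)\big)\leq\frac{32}{1-r}\max_{s\in S}\mu_t\big(c(s,x)\neq c(s,y)\big).\]
The right side tends to $0$ as $t\to0$. Apply Lemma \ref{L:criteria}(iv).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:OE}]
The group $\Gamma$ is residually finite, hence sofic. By \cite{Kielak}, some finite index subgroup maps onto $\ZZ$ with finitely generated kernel $N$. The preimages of the subgroups $n\ZZ$ have rank at most $\operatorname{rk}(N)+1$ and unbounded index. So $\Gamma$ has rank gradient zero, and (i) follows from Theorems \ref{T:real} and \ref{T:rf}.

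The deduction of (ii) is standard \cite{Popa1}. Let $\theta\colon X\to Y$ be an orbit equivalence with a free action of a residually finite group $\Lambda$, and define a cocycle by $\theta(gx)=c(g,x)\theta(x)$. By (i), $c(g,x)=u(gx)\rho(g)u(x)^{-1}$ for a homomorphism $\rho\colon\Gamma\to\Lambda$. The map $\theta'(x)=u(x)^{-1}\theta(x)$ satisfies $\theta'(gx)=\rho(g)\theta'(x)$. It is injective and measure-preserving on each level set of $u$.

Because the Bernoulli shift is free, the translates of a level set by $\ker\rho$ are essentially disjoint. So $\ker\rho$ is finite, and hence trivial. If $\theta'(x)=\theta'(x')$, then $x'=gx$ for some $g$, and $\rho(g)=e$ because $\Lambda$ acts freely. Thus $\theta'$ is injective, and so is an isomorphism of measure spaces. It sends distinct $\Gamma$-orbits into distinct $\Lambda$-orbits and is onto, so it maps each orbit onto an orbit. Therefore $\rho$ is onto, and $\theta'$ is a conjugacy.
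\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{Austin} T. Austin, \emph{The geometry of model spaces for probability-preserving actions of sofic groups}, Anal. Geom. Metr. Spaces 4 (2016).

\bibitem{Bowen} L. Bowen, \emph{Measure conjugacy invariants for actions of countable sofic groups}, J. Amer. Math. Soc. 23 (2010).

\bibitem{BTD} L. Bowen and R. Tucker-Drob, \emph{Superrigidity, measure equivalence, and weak Pinsker entropy}, Groups Geom. Dyn. 16 (2022).

\bibitem{ES} G. Elek and E. Szab\'o, \emph{Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005).

\bibitem{Furman} A. Furman, \emph{On Popa's cocycle superrigidity theorem}, Int. Math. Res. Not. (2007).

\bibitem{GS} D. Gaboriau and B. Seward, \emph{Cost, $\ell^2$-Betti numbers and the sofic entropy of some algebraic actions}, J. Anal. Math. 139 (2019); arXiv:1509.02482.

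\bibitem{Hayes} B. Hayes, \emph{Polish models and sofic entropy}, J. Inst. Math. Jussieu 17 (2018).

\bibitem{Hayes2} B. Hayes, \emph{Mixing and spectral gap relative to Pinsker factors for sofic groups}, Proc. Centre Math. Appl. Austral. Nat. Univ. 46 (2017).

\bibitem{Ioana} A. Ioana, \emph{Rigidity for von Neumann algebras}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem{Kerr} D. Kerr, \emph{Bernoulli actions of sofic groups have completely positive entropy}, Israel J. Math. 202 (2014).

\bibitem{Kielak} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Luck94} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem{Luck} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

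\bibitem{McD} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, London Math. Soc. Lecture Note Ser. 141.

\bibitem{MS} C. C. Moore and K. Schmidt, \emph{Coboundaries and homomorphisms for non-singular actions and a problem of H. Helson}, Proc. London Math. Soc. 40 (1980).

\bibitem{PS} J. Peterson and T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem{PT} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011).

\bibitem{Popa0} S. Popa, \emph{Some computations of $1$-cohomology groups and construction of non-orbit-equivalent actions}, J. Inst. Math. Jussieu 5 (2006).

\bibitem{Popa1} S. Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. 170 (2007).

\bibitem{Popa2} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).

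\bibitem{PSa} S. Popa and R. Sasyk, \emph{On the cohomology of Bernoulli actions}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem{Shl} D. Shlyakhtenko, \emph{Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly $1$-bounded}, J. Operator Theory 85 (2021).

\bibitem{TD} R. Tucker-Drob, \emph{Invariant means and the structure of inner amenable groups}, Duke Math. J. 169 (2020).

\end{thebibliography}

\end{document}
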